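# Almost Unperforated Refinement Monoids Are Realized by Regular Rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countable, conical, almost unperforated refinement monoid is the monoid of finitely generated projective modules over a von Neumann regular ring, which can be chosen as an algebra over any given countable field. No assumption is made on finite generation, cancellation or ideal structure.

In particular the Realization Problem has a positive solution for all countable tame monoids. Every countable almost unperforated interpolation group with order-unit is the ordered $K_0$-group of a unit-regular ring, and the projection monoid of every separable, unital, $\mathcal Z$-stable $C^*$-algebra of real rank zero comes from a regular ring. We also determine which countable almost unperforated monoids belong to regular $QB$-rings.

## 1. Introduction

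The non-stable $K_0$-theory of a ring $R$ is recorded in the monoid $\mathcal V(R)$ of equivalence classes of idempotent matrices over $R$. For unital $R$ these are the isomorphism classes of finitely generated projective modules. The monoid is *conical*, i.e. $x+y=0$ forces $x=y=0$. If $R$ is von Neumann regular, or just an exchange ring, it is also a *refinement monoid*: whenever $x_1+x_2=y_1+y_2$ there are $z_{ij}$ with $x_i=z_{i1}+z_{i2}$ and $y_j=z_{1j}+z_{2j}$, cf. [7, Corollary 1.3].

Much of the structure of a regular ring can be read from this monoid. The ring has stable rank one precisely when $\mathcal V(R)$ is cancellative, see [14, Chapter 4]. Ara, Pedersen and Perera showed in [9, Theorem 8.7] that it is a $QB$-ring precisely when $\mathcal V(R)$ cancels up to a pair of orthogonal ideals. To draw examples from such criteria one must know which monoids occur, a question raised by Goodearl in [15]. Wehrung [20] found a dimension group of cardinality $\aleph_2$ whose positive cone does not occur. What remains is known as the *Realization Problem*, cf. [1]:

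> Is every countable conical refinement monoid isomorphic to $\mathcal V(R)$ for a regular ring $R$?

The answer is positive for the cones of countable dimension groups by [13], for purely infinite simple monoids [8], and for graph monoids [4]. Ara, Bosa and Pardo [3] settled the finitely generated case by means of separated graphs; see also the recent work [2]. Direct limits of finitely generated refinement monoids are called *tame* in [5], and the other refinement monoids *wild*. The finitely generated case does not formally yield the tame case, since one would also have to realize the connecting maps. Particular wild monoids are realized in [6].

A monoid is *almost unperforated* if, for every $n\ge1$,
$$(n+1)x\le ny\quad\Longrightarrow\quad x\le y. \tag{$*$}$$
We shall prove the following.

**Theorem.** *Let $M$ be a countable, conical, almost unperforated refinement monoid and $k$ a countable field. There is a countable regular $k$-algebra $R$ with $\mathcal V(R)\cong M$. If $M$ has an order-unit $u$, then $R$ can be chosen unital with $[R]$ corresponding to $u$.*

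Every tame monoid satisfies $(*)$, and so do many wild ones. Neither countability assumption can be omitted, see Remark 6.6. The theorem does not cover monoids in which $(*)$ fails, so it is not a solution of the whole Realization Problem.

Finitely many isomorphisms between projective modules can be imposed universally, as in Bergman's work [10]. The difficulty is to adjoin inner inverses, since these create new projectives for which room must be found in $M$. We therefore move back and forth between finitely presented categories and certain regular categories, which we call *towers*. The monoid of a tower need not map to $M$, but it does map to an ultrapower of $M$, and each finite stage of the tower can then be returned to $M$.

The towers are built from two kinds of Toeplitz-like extensions. Their closest ancestors are the example of Chuang and Lee [12], used in [9, 7.16], the countable-field construction in [6], and the rational Leavitt algebras of [8] and [4]. The idea of choosing complements so that countably many operators become row- and column-finite appears in [12] and [16].

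In §2 we study infinitesimal elements of the ultrapower. In §3 we introduce the bordered matrices that make up our presentations. The two basic extensions and the towers are constructed in §4. Section 5 contains the main step, that every presentation with values in $M$ is represented in a tower. Finally, in §6 we prove the theorem and draw its consequences.

## 2. Infinitesimals

**2.1. Definitions.** Monoids are commutative, $0\in\mathbb N$, and $x\le y$ means that $x+z=y$ for some $z$. An *ideal* is a submonoid that is hereditary for $\le$. We write $\langle x\rangle$ for the ideal generated by $x$, and $\operatorname{Gr}(I)$ for the Grothendieck group of an ideal $I$. In a refinement monoid the ideals form a distributive lattice under sums and intersections.

Throughout, $M$ is a conical, almost unperforated refinement monoid, and $M^*\supset M$ is its ultrapower along a free ultrafilter on $\mathbb N$. By Łoś's theorem $M^*$ has the same three properties, and a finite system of equations with coefficients in $M$ is solvable in $M$ if it is solvable in $M^*$. Moreover, a countable system of equations and inequalities over $M^*$, in countably many unknowns, is solvable if every finite subsystem is. We refer to this as *saturation*.

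For $x,y$ in $M^*$ we write $x\ll y$ if $nx\le y$ for all $n$, and we put $\operatorname{Inf}(y)=\{x\mid x\ll y\}$. The finite refinement arguments in the next lemma are standard, cf. [19].

**2.2. Lemma.** *The following hold in $M^*$:*

(i) *$\operatorname{Inf}(y)$ is an ideal, and $\operatorname{Inf}(y)\subset\operatorname{Inf}(z)$ if $y\in\langle z\rangle$;*

(ii) $\operatorname{Inf}(x+y)=\operatorname{Inf}(x)+\operatorname{Inf}(y)$;

(iii) *if $a+c=b+c$, then $a=w+a'$ and $b=w+b'$, where $a',b'\ll c$ and $a'+c=b'+c$.*

*Proof.* (i) If $x\ll y\le mz$, then $(m+1)nx\le mz$, so $nx\le z$ for every $n$. If $x,x'\ll y$, then $x+x'\ll 2y$, whence $x+x'\ll y$.

(ii) Suppose that $2nz\le x+y$. Then $z=x_i+y_i$ for $1\le i\le 2n$, with $\sum x_i\le x$ and $\sum y_i\le y$. A common refinement gives $z=\sum z_E$, indexed by the subsets $E$ of $\{1,\dots,2n\}$, with $x_i=\sum_{E\ni i}z_E$ and $y_i=\sum_{E\not\ni i}z_E$. Let $z'$ be the sum of the terms with $|E|\ge n$, and $z''$ the sum of the others. Then $z=z'+z''$, $nz'\le x$ and $nz''\le y$. Now use saturation. The reverse inclusion follows from (i).

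(iii) Starting from $a_0=a$, $b_0=b$, $c_0=c$, refine repeatedly to get
$$a_{i-1}=w_i+a_i,\qquad b_{i-1}=w_i+b_i,\qquad c_{i-1}=a_i+c_i=b_i+c_i.$$
Then $na_n\le c$, $nb_n\le c$ and $a_n+c=b_n+c$. Again saturation applies. $\square$

A monoid is *separative* if two elements are equal whenever they generate the same ideal $I$ and have the same class in $\operatorname{Gr}(I)$, cf. [7, Lemma 2.1]. Results related to the next one can be found in [11].

**2.3. Proposition.** *The monoid $M^*$ is separative.*

*Proof.* Suppose first that $x+\varepsilon=y+\varepsilon$ with $\varepsilon\ll x,y$. Write $x=x'+\varepsilon$ with $2\varepsilon\le x'$, and $y=y'+\varepsilon$. By Lemma 2.2 we have $x'=w+a$ and $y'=w+b$, where $a+2\varepsilon=b+2\varepsilon$ and $a\le\varepsilon$. Since $2\varepsilon\le w+a\le w+\varepsilon$, it follows that
$$x=w+\varepsilon+a=w+\varepsilon+b=y.$$

Next suppose that $x+c=y+c$ with $c\le x,y$. Write $x=w+a$ and $y=w+b$, with $a,b\ll c$ and $a+c=b+c$. Then $x+b=y+a=y+b$, so $x=y$ by the first part.

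Finally, if $x$ and $y$ both generate $I$, every $c$ in $I$ is a finite sum of elements lying under both $x$ and $y$. These can be cancelled one at a time. $\square$

**2.4. Lemma.** *Let $I_1,\dots,I_n$ be ideals of $M^*$, and let $h_i\in\operatorname{Gr}(I_i)$ have sum zero in $\operatorname{Gr}(\sum I_i)$. There are elements $z_{ij}=-z_{ji}$ in $\operatorname{Gr}(I_i\cap I_j)$, $i\ne j$, with $h_i=\sum_{j\ne i}z_{ij}$ in $\operatorname{Gr}(I_i)$.*

*Proof.* For $n=2$ we can write $h_i=[a_i]-[b_i]$, with $a_i,b_i\in I_i$ and $a_1+a_2=b_1+b_2$. If $(w_{ij})$ refines this equation, take $z_{12}=[w_{12}]-[w_{21}]$. The general case follows by induction, since $I_n\cap\sum_{i<n}I_i=\sum_{i<n}I_n\cap I_i$. $\square$

**2.5. Lemma.** *Let $w=e_1+\dots+e_n$, and suppose that $h\in\operatorname{Gr}(\operatorname{Inf}(w))$ vanishes in $\operatorname{Gr}(\langle w\rangle)$. Then $h=\sum_i([a_i]-[b_i])$, where $a_i,b_i\ll e_i$ and $e_i+a_i=e_i+b_i$.*

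*Proof.* Put $I_j=\operatorname{Inf}(w)+\langle e_1+\dots+e_j\rangle$, and assume that $h$ vanishes in $\operatorname{Gr}(I_j)$. Lemma 2.4 gives $a,b$ in $I_{j-1}\cap\langle e_j\rangle$ such that $h=[a]-[b]$ in $\operatorname{Gr}(I_{j-1})$ and $[a]=[b]$ in $\operatorname{Gr}(\langle e_j\rangle)$. By separativity $e_j+a=e_j+b$, and by Lemma 2.2(iii) we may assume that $a,b\ll e_j$. Now $h-[a]+[b]$ belongs to $\operatorname{Gr}(\operatorname{Inf}(w))$ and vanishes in $\operatorname{Gr}(I_{j-1})$. Descending from $j=n$ we obtain the result. $\square$

**2.6. Lemma.** *Suppose that $\sum_i\alpha_ie_i=\sum_i\beta_ie_i$, with $e_i\in\langle w\rangle$ and $\alpha_i,\beta_i\in\mathbb N$. There are finitely many $f_j$ in $M^*$ and $n_{ij}$ in $\mathbb N$ such that*
$$e_i=\sum_jn_{ij}f_j+\varepsilon_i\ \text{ with }\ \varepsilon_i\ll w,\qquad \sum_i\alpha_in_{ij}=\sum_i\beta_in_{ij}\ \text{ for every }j.$$

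*Proof.* Let $Q$ be the quotient of $\langle w\rangle$ in which $x$ and $y$ are identified when $x+\varepsilon=y+\varepsilon'$ for some $\varepsilon,\varepsilon'\ll w$. This is a conical refinement monoid, and it is cancellative by Lemma 2.2. Thus it is the positive cone of an interpolation group.

We claim that $Q$ is unperforated. If $mx\le my$ in $Q$, write $x$ as a sum of $m$ elements under $y$, and interpolate to get $v\le x,y$ with $x\le mv$. Then $m(x-v)\le m(y-v)$ and $m(x-v)\le(m-1)x$. After $l$ such steps we have $x\le y+z$ with $m^lz\le(m-1)^lx$. Passing to representatives, with $x\le qw$, we obtain $z$ in $M^*$ such that
$$x\le y+z,\qquad m^lz\le\big((m-1)^lq+1\big)w.$$
For given $n$ and large $l$, condition $(*)$ yields $nz\le w$. By saturation we may take $z\ll w$, which proves the claim.

By the theorem of Grillet [17] and Effros, Handelman and Shen [13], the positive cone of an unperforated interpolation group is a direct limit of monoids $\mathbb N^r$. This gives the required equations in $Q$.

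Choose representatives $f_j$. For each $i$ we have $\sum_jn_{ij}f_j\le e_i+\varepsilon$ with $\varepsilon\ll w$. By refinement, the sum becomes $\le e_i$ when a summand from $\operatorname{Inf}(w)$ is removed from each copy of each $f_j$. A common refinement lets us remove the same summand from $f_j$ at all its occurrences. Then $e_i=\sum_jn_{ij}f_j+\varepsilon_i$, and $\varepsilon_i\ll w$ because $Q$ is cancellative. $\square$

**2.7. Definitions.** Let $P$ be a finite set, $d\colon\mathbb N^P\to M^*$ a homomorphism, and $\mathcal R$ a finite set of *relations*, i.e. pairs $(u,v)$ with $d(u)=d(v)$. We say that $U\subset P$ *meets* $u$ if it meets the support of $u$. A non-empty set $U$ is *closed* if, for each relation, it meets both sides or neither. Let $\mathcal U(u)$ be the family of closed sets meeting $u$, and put
$$\operatorname{Inf}(U)=\bigcap_{p\in U}\operatorname{Inf}(d(p)).$$

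**2.8. Proposition.** *For each relation $(u,v)$ we have $\operatorname{Inf}(d(u))=\sum_{U\in\mathcal U(u)}\operatorname{Inf}(U)$. Moreover, there are finitely many $e_i$ in $M^*$ and homomorphisms $s_i\colon\mathbb N^P\to\mathbb N$ such that:*

(i) *$d(p)=\sum_is_i(p)e_i$ for every $p$ in $P$;*

(ii) *if $(u,v)\in\mathcal R$ and $s_i(u)\ne s_i(v)$, then $e_i\in\operatorname{Inf}(U)$ for some $U$ in $\mathcal U(u)$.*

*Proof.* Put $U(e)=\{p\mid e\ll d(p)\}$. Call $e$ *settled* if $U(e)$ meets every side $u$ of a relation for which $e\ll d(u)$. In that case $U(e)$ is empty or closed. If $e$ is not settled, Lemma 2.2 writes it as a finite, possibly empty, sum of elements $e'$ with $U(e')\supsetneq U(e)$. Thus every element is a finite sum of settled ones, and the first assertion follows.

For the second, start with the elements $d(p)$ and the coordinate functions, and treat the relations in turn. For $(u,v)$, apply Lemma 2.6 with $w=d(u)$ to the equation $\sum s_i(u)e_i=\sum s_i(v)e_i$, using only the $e_i$ that occur in it. Replace these by the $f_j$, with functions $\sum_in_{ij}s_i$, and the $\varepsilon_i$, with functions $s_i$. Then (i) persists, and
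$$s_i(u)\ne s_i(v)\quad\Longrightarrow\quad e_i\ll d(u)$$
holds for the new family. The corresponding implications for earlier relations also persist, because $\varepsilon_i\le e_i$, and $f_j\le e_i$ when $n_{ij}\ne0$. At the end, split every $e_i$ into settled elements. $\square$

## 3. Systems

From now on $k$ is a countable, algebraically closed field. Categories are small, additive and $k$-linear, and functors are $k$-linear. If $H$ is a finite-dimensional vector space and $z$ an object, $H\otimes z$ is a sum of $\dim H$ copies of $z$. Our terminology is borrowed from linear control theory.

**3.1. Definitions.** A *type of the first kind* consists of the number $r=1$ and a finite non-empty set $\Lambda\subset k$. A *type of the second kind* consists of $r=2$, $\Lambda=\{0\}$ and a pair $A=(A_1,A_2)$ of square matrices over $k$ of the same size.

A *system* of a given type consists of an object $c$ (the *state*), objects $a_\lambda,b_\lambda$ (the *ports*), a morphism $x=(x_1,\dots,x_r)\colon c^r\to c$, and isomorphisms
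$$X_\lambda=\begin{pmatrix}x-\lambda&\beta_\lambda\\ \gamma_\lambda&\delta_\lambda\end{pmatrix}\colon\ c^r\oplus a_\lambda\longrightarrow c\oplus b_\lambda,\qquad\lambda\in\Lambda.$$
For the second kind $x-\lambda$ means $x$, and we also require that
$$1-A(x)=1-A_1\otimes x_1-A_2\otimes x_2$$
be invertible. We call $(c;a_\lambda;b_\lambda)$ the *signature* of the system.

**3.2. Lemma.** *Fix a type and a category.*

(i) *The signatures of systems are closed under direct sums, and include every $(0;z_\lambda;z_\lambda)$.*

(ii) *They include every $(z;0;0)$ for the first kind, and every $(z;0;z)$ for the second kind.*

(iii) *For the second kind, if $(c;a;z)$ and $(c';z;b)$ occur, so does $(c\oplus c';a;b)$.*

*Proof.* Part (i) is clear. In (ii), take for $x$ a scalar outside $\Lambda$, respectively a row $(\tau,0)$ with $\tau\ne0$ and $1-\tau A_1$ invertible. In (iii), compose the two isomorphisms along $z$. The new $x_i$ are triangular, with the old ones on the diagonal. $\square$

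**3.3. Collars.** Fix a type, a point $\lambda$ in $\Lambda$ and a number $n\ge1$. Let $\mathcal O=k\langle\langle\zeta_1,\dots,\zeta_r\rangle\rangle$, with augmentation ideal $\mathfrak m$. Each $f$ in $\mathcal O$ is uniquely of the form $f(0)+\sum\zeta_i\,\partial_if$. Consider the following finitely many operators on $\mathcal O$: the $\partial_i$, left multiplication by the $\zeta_i$, and left multiplication by

- the series $(\zeta_1+\lambda-\mu)^{-1}$, $\mu\in\Lambda\setminus\{\lambda\}$, for the first kind;
- the entries of $(1-A(\zeta))^{-1}$, for the second kind.

Let $Y_j$ be the span of the images of $1$ under products of at most $j$ of these operators. Since $Y_n$ is finite-dimensional we can choose $\nu>n$ with $Y_n\cap\mathfrak m^{\nu-1}=0$. Put $H=\mathcal O/\mathfrak m^\nu$, and regard $Y_n$ as a subspace of $H$.

Let $y\colon H^r\to H$ be given by left multiplication with the elements $\lambda+\zeta_i$, and let $\varphi\colon k\to H$ send $1$ to $1$. The map $y-\lambda$ has image $\mathfrak mH$ and kernel $(\mathfrak m^{\nu-1}H)^r$, the latter of dimension $D=r^\nu$. We can therefore choose $\psi\colon H^r\to k^D$ that is bijective on this kernel and vanishes on $Y_n^r$. Then
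$$\begin{pmatrix}y-\lambda&\varphi\\ \psi&0\end{pmatrix}\colon H^r\oplus k\longrightarrow H\oplus k^D$$
is invertible, and so are $y-\mu$ for $\mu\ne\lambda$, respectively $1-A(y)$. We call $(H,y,\varphi,\psi)$ a *collar of depth $n$ at $\lambda$*. For the first kind $D=1$, and for the second kind $\dim H=D-1$.

**3.4. Lemma.** *Take a collar of depth $1$ at $\lambda$. If there is a system with state $c$ and ports $a\oplus z^D$ and $b\oplus z$ at $\lambda$, then there is one with state $c\oplus(H\otimes z)$, ports $a$ and $b$ at $\lambda$, and unchanged ports elsewhere.*

*Proof.* Let $\beta\colon z^D\to c$, $\gamma\colon c^r\to z$ and $\delta\colon z^D\to z$ be the indicated blocks of $X_\lambda$, and put
$$x'=\begin{pmatrix}x&\beta\psi\\ \varphi\gamma&y+\varphi\delta\psi\end{pmatrix}.$$
Decompose $H^r=\ker(y-\lambda)\oplus\ker\psi$ and $H=\varphi(k)\oplus\mathfrak mH$. Then $x'-\lambda$ is the direct sum of an isomorphism and the matrix obtained from $X_\lambda$ by deleting the $a$-column and the $b$-row. Restoring these gives an isomorphism $X'_\lambda$.

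For $\mu\ne\lambda$, extend $\beta_\mu$ and $\gamma_\mu$ by zero. Each remaining matrix to be inverted then has the form
$$\begin{pmatrix}\sigma&B_1\hat\psi\\ \hat\varphi B_2&\sigma_0+\hat\varphi B_3\hat\psi\end{pmatrix}.$$
Here $(\sigma,\sigma_0)$ is $(X_\mu,\,y-\mu)$ or $(1-A(x),\,1-A(y))$, while $\hat\varphi=1\otimes\varphi$, and $\hat\psi$ is the column formed by the maps $1\otimes\psi_i$. The entries of $\sigma_0^{-1}\hat\varphi$ lie in $Y_1$, so $\hat\psi\sigma_0^{-1}\hat\varphi=0$. Hence the lower right block $\sigma_1$ is invertible, and $\hat\psi\sigma_1^{-1}\hat\varphi=0$. Its Schur complement is therefore $\sigma$, which is invertible. $\square$

**3.5. Padding.** Choose a collar $H_\lambda$ of depth $n$ at each $\lambda$. Given a system with signature $(c';a_\lambda^D;b'_\lambda)$, whose maps we mark with primes, put $b_\lambda=(b'_\lambda)^D$ and
$$c=\bigoplus_\lambda(H_\lambda\otimes a_\lambda)\ \oplus\ c'\ \oplus\ \bigoplus_\lambda(H_\lambda\otimes b'_\lambda).$$
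In element notation, define $x$ on $c^r$ by
$$x(u,v,w)=\Big((yu_\lambda)_\lambda,\ \ x'v+\sum_\lambda\beta'_\lambda\psi u_\lambda,\ \ \big(yw_\lambda+\varphi(\gamma'_\lambda v+\delta'_\lambda\psi u_\lambda)\big)_\lambda\Big).$$
Let $\beta_\lambda$ be $\varphi\colon a_\lambda\to H_\lambda\otimes a_\lambda$, let $\gamma_\lambda(u,v,w)=\psi w_\lambda$, and let $\delta_\lambda=0$. The equation $X_\lambda(u,v,w,\alpha)=(u^\circ,v^\circ,w^\circ,\omega)$ is solved uniquely by the following steps, where $\mu$ runs over $\Lambda\setminus\{\lambda\}$:
$$
\begin{aligned}
&(1)\quad u_\mu=(y-\lambda)^{-1}u_\mu^\circ;\\
&(2)\quad (y-\lambda)w_\lambda+\varphi\eta=w^\circ_\lambda,\qquad\psi w_\lambda=\omega;\\
&(3)\quad X'_\lambda(v,\xi)=\big(v^\circ-\textstyle\sum_\mu\beta'_\mu\psi u_\mu,\ \eta\big);\\
&(4)\quad (y-\lambda)u_\lambda+\varphi\alpha=u_\lambda^\circ,\qquad\psi u_\lambda=\xi;\\
&(5)\quad w_\mu=(y-\lambda)^{-1}\big(w^\circ_\mu-\varphi(\gamma'_\mu v+\delta'_\mu\psi u_\mu)\big).
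\end{aligned}
$$
For the second kind, $1-A(x)$ is triangular with invertible diagonal. Thus we have a system with signature $(c;a_\lambda;b_\lambda)$, the *padding* of the given one.

Write $T=c\oplus\bigoplus_\lambda(a_\lambda\oplus b_\lambda)=c'\oplus T^\circ$. A morphism between sums of copies of the $a_\lambda$ and $b'_\lambda$ is *scalar* if it is a matrix over $k$ that only connects copies of the same object. When $a_\lambda$ is given as a power of an object $a$, we use the copies of $a$. A *structure map* is a block of some $X_\lambda^{\pm1}$ or of $(1-A(x))^{-1}$, possibly composed with scalar endomorphisms of the ports, and regarded as an endomorphism of $T$.

**3.6. Lemma.** *Let $f$ be a product of at most $n$ structure maps. The restriction of $f$ to the ports is a scalar map into $T^\circ$. The composite of $f$ with the projection onto the ports vanishes on $c'$ and is scalar on $T^\circ$.*

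*Proof.* For $0\le j\le n$, and using the collar at $\lambda$ in each term, put
$$
\begin{aligned}
O_j&=\bigoplus_\lambda\Big(a_\lambda\oplus b_\lambda\oplus(Y_j\otimes a_\lambda)\oplus(\mathfrak m^{\nu-j}H\otimes b'_\lambda)\Big),\\
I_j&=c'\oplus\bigoplus_\lambda\Big((\mathfrak m^{\nu-j}H\otimes a_\lambda)\oplus(Y_j\otimes b'_\lambda)\Big).
\end{aligned}
$$
It suffices to show that, for $j<n$, each structure map

(a) sends $O_j$ into $O_{j+1}$ by a scalar map;

(b) sends $I_j$ into $I_{j+1}$ and induces a scalar map $T/I_j\to T/I_{j+1}$.

For the blocks of $X_\lambda$ and of the triangular matrix $(1-A(x))^{-1}$, this follows from the formula for $x$. Indeed, left multiplications preserve the powers of $\mathfrak m$, those that occur send $Y_j$ into $Y_{j+1}$, and $\psi$ vanishes on $Y_n^r$.

For $X_\lambda^{-1}$ we use (1)–(5). Take data in $O_j$. Then $u_\mu$ lies in $Y_{j+1}$, so $\psi u_\mu=0$. Since $w_\lambda^\circ$ has no constant term, $\eta=0$, and the components of $w_\lambda$ lie in $\mathfrak m^{\nu-j-1}H$. Thus $v=0$ and $\xi=0$. Consequently $u_\lambda=(\partial_iu_\lambda^\circ)_i$ and $\alpha=u_\lambda^\circ(0)$, while $w_\mu$ lies in $\mathfrak m^{\nu-j}H$. This proves (a).

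Now take data in $I_j$, so that $\omega=0$. Then $u_\mu$ lies in $\mathfrak m^{\nu-j}H$, and $w_\lambda=(\partial_iw^\circ_\lambda)_i$. Whatever $v$ and $\xi$ may be, $\alpha=0$, the components of $u_\lambda$ lie in $\mathfrak m^{\nu-j-1}H$, and $w_\mu$ lies in $Y_{j+1}$. Finally, for arbitrary data, the only non-scalar contributions are $v$, the contribution of $\xi$ in (4), and the last term in (5). These all lie in $I_1$, which proves (b). $\square$

**3.7. Definitions.** A *presentation* $\Pi$ consists of a finite set $P$ of *vertices*, finitely many *system symbols* (a type together with a signature in $\mathbb N^P$), and finitely many *isomorphism symbols* (pairs $(u,v)$ in $\mathbb N^P$).

The category $\mathcal A(\Pi)$ has as objects the finite sums of vertices. It is generated by the entries of the prescribed matrices and of their inverses, subject only to the defining equations. A functor from $\mathcal A(\Pi)$ thus amounts to a choice of objects, systems and isomorphisms as prescribed by $\Pi$. Since $\mathcal A(\Pi)$ is finitely presented, every functor from it to a direct limit factors through a finite stage.

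The *relations* of $\Pi$ are the isomorphism symbols and the pairs $(rc+a_\lambda,\,c+b_\lambda)$ coming from the system symbols. A *valuation* in $M$ or $M^*$ is a homomorphism $d$ on $\mathbb N^P$ that satisfies the relations and has $d(a_\lambda+b_\lambda)\in\langle d(c)\rangle$ for every system symbol.

## 4. Blocks and Towers

**4.1. Definitions.** A category $\mathcal S$ is *regular* if idempotents split in it and each morphism $f$ satisfies $fgf=f$ for some $g$. Its isomorphism classes form a conical refinement monoid $\mathcal V(\mathcal S)$.

We identify an ideal of $\mathcal V(\mathcal S)$ with the corresponding full subcategory, and form the quotient category by killing the morphisms that factor through it. A morphism that is invertible in the quotient has its kernel and cokernel in the ideal. Hence two objects that become isomorphic in the quotient have the form $Y\oplus Y_1$ and $Y\oplus Y_2$, with $Y_1,Y_2$ in the ideal.

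**4.2. The Blocks.** We define direct limits $\mathcal B=\varinjlim\mathcal B_m$, in which $\mathcal B_m$ is presented by a single system symbol with state $c_m$.

*The block $\Theta_Z$*, for a finite set $Z\subset k$. Choose finite non-empty sets $Z\subset\Lambda_0\subset\Lambda_1\subset\cdots$ with union $k$. The vertices of $\mathcal B_m$ are $c_m$ and $a_z,b_z$ for $z\in Z$. The system is of the first kind, with set $\Lambda_m$. Its ports are $a_z,b_z$ at $z\in Z$, and zero at the other points.

*The block $\Xi$.* Enumerate the pairs of square matrices over $k$, and let $A^{(m)}$ be the direct sum of the first $m+1$ pairs. The vertices of $\mathcal B_m$ are $c_m,a,b_m$. The system is of the second kind, with pair $A^{(m)}$ and signature $(c_m;E_ma;b_m)$. Here $E_0=1$, and the later $E_m$ are determined below. We fix one such block once and for all.

Suppose that $\mathcal B_0\to\dots\to\mathcal B_m$ have been defined. Choose $n_m\ge1$ so large that each product of at most $m$ generators of any $\mathcal B_j$, $j\le m$, has entries in $\mathcal B_m$ that are linear combinations of products of at most $n_m$ generators. Choose collars of depth $n_m$ for the type of $\mathcal B_m$. In the case of $\Xi$, let $D_m$ be the associated number $D$, and put $E_{m+1}=D_mE_m$.

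The system in $\mathcal B_{m+1}$ is in particular a system of the type of $\mathcal B_m$, so its padding defines a functor $\mathcal B_m\to\mathcal B_{m+1}$. Under this functor
$$c_m=C_m\oplus c_{m+1},$$
where $C_m$ is the sum of the collars. For $\Xi$ we have $b_m=b_{m+1}^{D_m}$ and $C_m=(a^{E_m}\oplus b_{m+1})^{D_m-1}$. Put $C_{<m}=C_0\oplus\dots\oplus C_{m-1}$.

The vertices other than $c_m$ are the *legs*. Their finite sums, with scalar morphisms, form a semisimple category $\mathcal L_m$, and we put $\mathcal L=\varinjlim\mathcal L_m$. Each $C_m$ generates $\mathcal V(\mathcal L)$ as an ideal.

Padding is triangular. Therefore, in the limit, the morphism $x$ of every stage of $\Theta_Z$ has $x-z$ invertible for all $z\notin Z$. Likewise, at every stage of $\Xi$ the matrix $1-A(x)$ is invertible for all $A$.

**4.3. Proposition.** *Let $\mathcal B$ be a block.*

(i) *$\mathcal L$ is a full subcategory of $\mathcal B$. Every morphism from an object of $\mathcal L$ to $c_0$ factors through the inclusion of some $C_{<m}$, and every morphism in the opposite direction factors through the projection onto some $C_{<m}$.*

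(ii) *The endomorphism ring of $c_0$ in $\mathcal B/\mathcal L$ is $k(t)$ for $\Theta_Z$. For $\Xi$ it is a regular ring whose monoid $\mathcal V$ is $\{0,\infty\}$.*

(iii) *If two sums of vertices are isomorphic in $\mathcal B_m$, their formal difference is an integral combination of the elements $a_z-b_z$, respectively an integral multiple of $c_m+E_ma-b_m$.*

*Proof.* (i) A given morphism has, for large $m$, entries of degree at most $n_m$ in $\mathcal B_m$. If its source or target lies in $\mathcal L$, Lemma 3.6 shows that it becomes scalar in $\mathcal B_{m+1}$, with no component at $c_{m+1}$. This proves fullness and the two factorizations. By Lemma 3.2(i), each leg is non-zero in some representation of $\mathcal B_m$ on vector spaces. Hence $\mathcal L_m\to\mathcal B_m$ is faithful.

(ii) Modulo the legs, $\mathcal B_m$ is generated by a universal system with zero ports, and the connecting functors send $x$ to $x$. For $\Theta_Z$ we obtain $k(t)$. For $\Xi$ we obtain the universal localization of $k\langle x_1,x_2\rangle$ at the row $(x_1,x_2)$ and at all matrices $1-A(x)$. By linearization, it inverts all square matrices with invertible constant term. Up to passing to the opposite ring, this is the regular algebra of the quiver with one vertex and two loops. By [4, Theorem 4.2] it is regular, with monoid $\langle c\mid c=2c\rangle$.

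(iii) Apply the representations on finite-dimensional vector spaces given by Lemma 3.2(i) and (ii). For $\Theta_Z$ they have either $\dim c_m=1$, or $\dim a_z=\dim b_z=1$ for a single $z$, all other dimensions being zero. For $\Xi$ they give $(c_m,a,b_m)$ the dimensions $(1,0,1)$ and $(0,1,E_m)$. The formal difference is annihilated by these dimension vectors, which is the assertion. $\square$

**4.4. Attaching a Block.** Let $\mathcal S$ be a regular category and $F\colon\mathcal L\to\mathcal S$ a functor. Put $\Gamma=\operatorname{End}_{\mathcal B}(c_0)$. By Proposition 4.3(i), each element of $\Gamma$ determines, multiplicatively, a row- and column-finite matrix over $\mathcal L$ relative to $C_0,C_1,\dots$. The ideal $\Gamma_0$ of morphisms factoring through $\mathcal L$ is $\varinjlim\operatorname{End}(C_{<m})$.

Applying $F$, we let $\Gamma$ act on the ring of finite matrices $\Delta=\varinjlim\operatorname{End}_{\mathcal S}(FC_{<m})$. Adjoin to $\mathcal S$ an object $c_0$ with
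$$\operatorname{Hom}(Y,c_0)=\varinjlim\operatorname{Hom}(Y,FC_{<m}),\qquad\operatorname{Hom}(c_0,Y)=\varinjlim\operatorname{Hom}(FC_{<m},Y),$$
$$\operatorname{End}(c_0)=(\Gamma\ltimes\Delta)/\{(g,-Fg)\mid g\in\Gamma_0\},$$
composition being matrix multiplication. Then $\Delta$ is an ideal of $\operatorname{End}(c_0)$, with quotient $\Gamma/\Gamma_0$.

Let $\mathcal S'$ be the completion under finite sums and summands. It contains $\mathcal S$ as a full subcategory, and $F$ extends to $\mathcal B\to\mathcal S'$. We keep the name $c_m$ for the image of $c_m$. All the $c_m$ generate the same ideal, and this ideal contains $F(\mathcal L)$.

**4.5. Proposition.** *The category $\mathcal S'$ is regular, and each of its objects is isomorphic to $c_m^n\oplus Y$ for some $m,n$ and some $Y$ in $\mathcal S$. If $\mathcal V(\mathcal S)$ is separative, so is $\mathcal V(\mathcal S')$.*

*Proof.* The ring $\operatorname{End}(c_0^n\oplus Y)$ has the regular ideal $\varinjlim\operatorname{End}(FC_{<m}^n\oplus Y)$, with quotient $\mathbb M_n(\Gamma/\Gamma_0)$. An extension of regular rings is regular. An exchange ring is separative if an ideal and the corresponding quotient are separative, [7, Theorem 4.2]. In view of Proposition 4.3(ii), this proves the first and last assertions.

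Finitely generated projective modules over $\Gamma/\Gamma_0$ are free, so any object is isomorphic to some $c_0^n$ modulo $\mathcal S$. By 4.1 it is the sum of an object of $\mathcal S$ and $(1-e)c_0^n$, where $e$ is an idempotent in $\mathbb M_n(\Delta)$. As $e$ is supported on some $FC_{<m}^n$, we have $(1-e)c_0^n=c_m^n\oplus(1-e)FC_{<m}^n$. $\square$

**4.6. Proposition.** *Let $\chi\colon\mathcal V(\mathcal S)\to M^*$ be a homomorphism. Suppose that elements $\bar c_m$ of $M^*$ satisfy*
$$\bar c_m=\bar c_{m+1}+\chi(FC_m),\qquad r\bar c_0+\chi(Fa_\lambda)=\bar c_0+\chi(Fb_\lambda),$$
*where $a_\lambda,b_\lambda$ run over the ports at stage $0$. Then $\chi$ extends to $\mathcal V(\mathcal S')$ with $\chi(c_m)=\bar c_m$.*

*Proof.* The $\bar c_m$ generate one ideal $I$, which contains $\chi F(\mathcal L)$. We assign the value $n\bar c_m+\chi(Y)$ to $c_m^n\oplus Y$. This is compatible with increasing $m$, so it suffices to consider an isomorphism
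$$\theta\colon c_m^n\oplus Y\longrightarrow c_m^{n'}\oplus Y'.$$
Since $\Gamma/\Gamma_0\ne0$, either $n=n'=0$ and there is nothing to prove, or both are positive.

Choose $f\colon c_m^n\to c_m^{n'}$ and $f'\colon c_m^{n'}\to c_m^n$ in $\mathcal B$ that agree with $\theta$ and $\theta^{-1}$ modulo $\mathcal S$. For large $l$, the maps $\theta$ and $Ff$ agree on the summand $c_l^n$, and $f'f$ is the identity on that summand. Thus $f$ embeds $c_l^n$ as a summand of $c_m^{n'}$. The complementary idempotent factors through $\mathcal L$, so
$$c_m^{n'}\cong c_l^n\oplus L\quad\text{in }\mathcal B,\qquad L\in\mathcal L.$$
Passing to cokernels, $\theta$ gives $F(C_m\oplus\dots\oplus C_{l-1})^n\oplus Y\cong FL\oplus Y'$ in $\mathcal S$. Hence
$$n\bar c_m+\chi(Y)=n\bar c_l+\chi(FL)+\chi(Y').$$

It remains to show that $n\bar c_l+\chi(FL)=n'\bar c_m$. Both sides generate $I$, so by Proposition 2.3 we may compare them in $\operatorname{Gr}(I)$. The displayed isomorphism in $\mathcal B$ exists at some finite stage $j$, so Proposition 4.3(iii) applies. The elements $a_z-b_z$ have value zero in $\operatorname{Gr}(I)$ by hypothesis. The value of $c_j+E_ja-b_j$ is independent of $j$, by the formulas in 4.2, and it is zero for $j=0$. $\square$

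**4.7. Definitions.** A *ground category* is a finite direct sum of categories of two sorts. The first is the category of finite-dimensional vector spaces, whose simple object we call a *plain node*. The second is the part of $\mathcal L$ generated by the objects $b_m$ of $\Xi$. We denote a copy of this sequence by $\mathbf l_m=\mathbf l_{m+1}^{D_m}$, and call $\mathbf l_0$ a *divisible node*. The monoids of the two sorts are $\mathbb N$ and $\mathbb N[\frac12]$.

A *tower* is obtained from a ground category by attaching finitely many blocks in succession, each state $c_0$ becoming a new *node*. We require that the legs $a,a_z,b_z$ go to finite sums of earlier nodes, and that the sequence $(b_m)$ go to a finite sum of sequences $(\mathbf l_m)$. By Proposition 4.5, towers are regular and separative.

**4.8. Proposition.** *Every tower is equivalent to a direct limit $\varinjlim\mathcal A(\Pi_m)$, in such a way that the ports of each system symbol of $\Pi_m$ lie in the ideal of the tower generated by its state.*

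*Proof.* This is clear for a ground category. Suppose that it holds for $\mathcal S$, and attach a block. Add to $\Pi_m$ the vertex $c_m$ and the system symbol of $\mathcal B_m$, with the legs replaced by their images. Padding gives connecting functors; let $\mathcal S''$ be the limit. It is generated by the images of $\mathcal S$ and $\mathcal B$, which agree on $\mathcal L$, and there is a natural functor $\mathcal S''\to\mathcal S'$.

Consider the full subcategories formed by $c_0$ and the objects of $\mathcal S$. By Proposition 4.3(i), the matrix multiplication rules of 4.4 hold in $\mathcal S''$, so on these subcategories our functor has a section. The section is full, because its image contains the morphisms coming from $\mathcal S$ and $\mathcal B$, and every $c_m$ is a summand of $c_0$. Hence $\mathcal S''\to\mathcal S'$ is fully faithful. It is essentially surjective by Proposition 4.5. The assertion about ports was noted in 4.4. $\square$

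## 5. Representations in Towers

**5.1. Construction.** Let $\Pi$ be a presentation with a valuation $d$ in $M$. For each system symbol, add a new vertex $p$, with a suitable value, and a relation
$$\Big(p+\sum_\lambda(a_\lambda+b_\lambda),\ nc\Big),\qquad n\ge1, \tag{$**$}$$
satisfied by $d$. Let $P$ and $\mathcal R$ be the resulting sets of vertices and relations. Take $e_i$ and $s_i$ from Proposition 2.8, and put $I(u)=\{i\mid s_i(u)>0\}$.

We build a tower $\mathcal S$ and a homomorphism $\chi\colon\mathcal V(\mathcal S)\to M^*$. Nodes are printed in boldface. We first specify them as symbols with values in $M^*$, beginning with nodes $\mathbf e_i$ of value $e_i$.

*Step 1.* Let $\varrho=(u,v)$ be a relation. The element $\sum_i(s_i(u)-s_i(v))[e_i]$ belongs to $\operatorname{Gr}(\operatorname{Inf}(d(u)))$ and vanishes in $\operatorname{Gr}(\langle d(u)\rangle)$. By Lemma 2.5 it equals $\sum_{i\in I(u)}([a_{i\varrho}]-[b_{i\varrho}])$, where
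$$a_{i\varrho},b_{i\varrho}\ll e_i,\qquad e_i+a_{i\varrho}=e_i+b_{i\varrho}.$$
By Proposition 2.8 we can split $a_{i\varrho}$ and $b_{i\varrho}$ into elements of the ideals $\operatorname{Inf}(U)$, $U\in\mathcal U(u)$. Introduce a plain node for each piece, and let $\mathbf a_{i\varrho},\mathbf b_{i\varrho}$ be the corresponding sums. In the free abelian group on the nodes we then have
$$\sum_i\big(s_i(u)-s_i(v)\big)\mathbf e_i=\sum_{i\in I(u)}(\mathbf a_{i\varrho}-\mathbf b_{i\varrho})+\sum_{U\in\mathcal U(u)}(\mathbf h^+_{U\varrho}-\mathbf h^-_{U\varrho}), \tag{$***$}$$
where $\mathbf h^\pm_{U\varrho}$ are sums of nodes with values in $\operatorname{Inf}(U)$. The last sum has value zero in $\operatorname{Gr}(\operatorname{Inf}(d(u)))$. By Lemma 2.4, after adding plain nodes that cancel in this sum, we may assume that each difference $\mathbf h^+_{U\varrho}-\mathbf h^-_{U\varrho}$ has value zero in $\operatorname{Gr}(\operatorname{Inf}(U))$.

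*Step 2.* Let $h^\pm_{U\varrho}$ denote the values of $\mathbf h^\pm_{U\varrho}$. For each closed $U$ choose $f_U$ in $\operatorname{Inf}(U)$ such that, for all relevant $\varrho$,
$$h^\pm_{U\varrho}\ll f_U,\qquad f_U+h^+_{U\varrho}=f_U+h^-_{U\varrho}.$$
This is possible by saturation, since a large multiple of a suitable element of $\operatorname{Inf}(U)$ meets any finite number of the requirements.

*Step 3.* For every $q$ in $U$ we have $f_U\in\sum_{i\in I(q)}\operatorname{Inf}(e_i)$. By a common refinement, $f_U=\sum_\alpha l^\alpha$, where for each $\alpha$ and each $q\in U$ there is an index $i(\alpha,q)$ in $I(q)$ with $l^\alpha\ll e_{i(\alpha,q)}$. We use disjoint sets of indices $\alpha$ for different $U$. There are elements $l^\alpha_m$ and $g_{U,m}$ of $M^*$ with
$$l^\alpha_m=D_ml^\alpha_{m+1},\qquad l_0^\alpha\ll e_{i(\alpha,q)},\qquad g_{U,0}+f_U=\sum_\alpha l^\alpha_0,$$
$$g_{U,m}=g_{U,m+1}+(D_m-1)\Big(E_mf_U+\sum_\alpha l^\alpha_{m+1}\Big).$$
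Indeed, the requirements involving only indices $m\le n$ are met by
$$l^\alpha_m=(E_n^2/E_m)\,l^\alpha,\qquad g_{U,m}=(E_n^2/E_m-E_m)f_U,$$
so saturation applies.

*Step 4.* The ground category has the plain nodes of Step 1, and sequences $(\mathbf l^\alpha_m)$ with values $l^\alpha_m$. Put $\mathbf l_{U,m}=\bigoplus_\alpha\mathbf l^\alpha_m$. Choose $\kappa\ge1$ at least as large as every $|\Lambda|$ occurring in $\Pi$. We attach three layers of blocks.

(a) For each $i$, a block $\Theta_{Z_i}$ with states $\mathbf e_{i,m}$, where $\mathbf e_{i,0}=\mathbf e_i$. Its pairs of ports are the $(\mathbf a_{i\varrho},\mathbf b_{i\varrho})$, the $(\mathbf b_{i\varrho},\mathbf a_{i\varrho})$, and the $(\mathbf l_0^\alpha,\mathbf l_0^\alpha)$ for which $i=i(\alpha,q)$ for some $q$. Each pair is used at $\kappa$ different points of $Z_i$.

(b) For each $U$, a block of the form $\Theta_Z$ with node $\mathbf f_U$ of value $f_U$, whose pairs of ports are the $(\mathbf h^+_{U\varrho},\mathbf h^-_{U\varrho})$.

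(c) For each $U$, a block $\Xi$ with $a\mapsto\mathbf f_U$ and $b_m\mapsto\mathbf l_{U,m}$, and with states $\mathbf g_{U,m}$ of value $g_{U,m}$.

Proposition 4.6 extends $\chi$ over each block. In (a) and (b), the values of the ports are infinitesimal relative to the value of the node, so the sequence $(\bar c_m)$ exists by saturation. In (c) it was provided by Step 3.

Write $\mathbf g_U$ and $\mathbf l_U$ for the objects at stage $0$. We have
$$\mathbf g_U^2\oplus\mathbf f_U\cong\mathbf g_U\oplus\mathbf l_U,\qquad\chi(\mathbf g_U\oplus\mathbf f_U)=\chi(\mathbf l_U).$$

*Step 5.* Let $q\in P$. The first collars of the $\mathbf e_i$, $i\in I(q)$, together contain $\bigoplus_{U\ni q}\mathbf l_U$. Thus
$$\bigoplus_i\mathbf e_i^{s_i(q)}\cong\bigoplus_i\mathbf e_{i,1}^{s_i(q)}\oplus\mathbf r_q\oplus\bigoplus_{U\ni q}\mathbf l_U$$
for some object $\mathbf r_q$. We define
$$\Phi(q)=\bigoplus_i\mathbf e_{i,1}^{s_i(q)}\oplus\mathbf r_q\oplus\bigoplus_{U\ni q}(\mathbf g_U\oplus\mathbf f_U),$$
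and extend $\Phi$ additively to $\mathbb N^P$. Then $\chi\Phi=d$.

For $c$ in $\mathbb N^P$, let $J_c$ be the ideal generated by $\Phi(c)$. It is also generated by the $\mathbf e_i$, $i\in I(c)$, and the $\mathbf g_U$, $U\in\mathcal U(c)$. Let $K_c\subset J_c$ be the ideal generated by the same $\mathbf g_U$ and by the ports of the same $\mathbf e_i$.

**5.2. Lemma.** *If $(u,v)\in\mathcal R$, then $\Phi(u)\cong\Phi(v)$. Moreover, if $s_i(u)\ne s_i(v)$, then $\mathbf e_i\in\langle\mathbf f_U\rangle$ for some $U$ in $\mathcal U(u)$.*

*Proof.* Such an $\mathbf e_i$ occurs in some $\mathbf h^\pm_{U\varrho}$ by $(***)$, so it lies in $\langle\mathbf f_U\rangle\subset\langle\mathbf g_U\rangle$. Since $\mathcal U(u)=\mathcal U(v)$, it follows that $J_u=J_v$.

In $\operatorname{Gr}(J_u)$ we have $[\mathbf g_U]+[\mathbf f_U]=[\mathbf l_U]$ for $U\in\mathcal U(u)$. Hence $[\Phi(u)]-[\Phi(v)]$ is the class of the left side of $(***)$. Each term on the right is the difference of a pair of ports in a system of the first kind with state in $J_u$, so it vanishes. Now use that $\mathcal V(\mathcal S)$ is separative. $\square$

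Applied to $(**)$, this shows that $\Phi(a_\lambda),\Phi(b_\lambda)\in J_c$ for every system symbol. The same relation shows that a closed set meeting $a_\lambda$ or $b_\lambda$ also meets $c$.

**5.3. Lemma.** *If $Y\in K_c$, then $Y\oplus\bigoplus_i\mathbf e_{i,m}^{s_i(c)}$ is isomorphic to a summand of $\Phi(c)$ for all large $m$. In particular, $\Phi(c)\cong Y\oplus Y'$ for some $Y'$ that generates $J_c$.*

*Proof.* By refinement it suffices to prove the first assertion for a vertex $c=q$. Let $W$ be the sum of all ports of the $\mathbf e_i$, $i\in I(q)$, and put $G=\bigoplus_{U\ni q}\mathbf g_U$. Given $n$, the collars of the $\mathbf e_i$ show that $\Phi(q)$ contains
$$\bigoplus_i\mathbf e_{i,m}^{s_i(q)}\oplus W^{2n}\oplus G$$
as a summand for large $m$. Now $W$ contains $\bigoplus_{U\ni q}\mathbf l_U$, and $\mathbf g_U\oplus\mathbf l_U^n$ contains $\mathbf g_U^{n+1}$. So $W^{2n}\oplus G$ contains $(W\oplus G)^n$, which contains $Y$ when $n$ is large.

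For the second assertion, apply the first to the sum of $Y$ and the $\mathbf g_U$, $U\in\mathcal U(c)$. $\square$

**5.4. Lemma.** *For every symbol $(c;a_\lambda;b_\lambda)$ of the first kind in $\Pi$, there is a system of the same type in $\mathcal S$ with signature $(\Phi(c);\Phi(a_\lambda);\Phi(b_\lambda))$.*

*Proof.* The category $J_c/K_c$ is generated by the $\mathbf e_i$, $i\in I(c)$. By 4.4 and Proposition 4.3(ii) there are no non-zero morphisms between different ones, and each has endomorphism ring $k(t)$ or $0$. Thus $K_1(J_c/K_c)$ is generated by scalars and by the elements $t-z$ in the various factors. The index of $t-z$ in the $i$th factor is zero if $z\notin Z_i$, and otherwise it is, up to sign, the difference of the ports at $z$. By exactness of
$$K_1(J_c/K_c)\longrightarrow\operatorname{Gr}(K_c)\longrightarrow\operatorname{Gr}(J_c),$$
these differences generate the kernel of the second map. (This is the usual sequence for an ideal in the regular ring $\operatorname{End}(\Phi(c))$.)

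By Lemma 5.2, $\Phi(c)\oplus\Phi(a_\lambda)\cong\Phi(c)\oplus\Phi(b_\lambda)$. Cancelling in $J_c/K_c$ and using 4.1, we obtain
$$\Phi(a_\lambda)\cong V_\lambda\oplus a'_\lambda,\qquad\Phi(b_\lambda)\cong V_\lambda\oplus b'_\lambda,\qquad a'_\lambda,b'_\lambda\in K_c,$$
and $[a'_\lambda]-[b'_\lambda]$ lies in the kernel just described.

Each pair of ports of $\mathbf e_i$ occurs in both orders, and at least $|\Lambda|$ times. So for each $i\in I(c)$ we can choose disjoint subsets $Z_{i\lambda}$ of $Z_i$, $\lambda\in\Lambda$, and multiplicities $n_{iz}\ge1$ for their points, with the following property. If $a''_\lambda$ and $b''_\lambda$ are the sums over $i$ and $z\in Z_{i\lambda}$ of $n_{iz}$ copies of the first, respectively second, port at $z$, then
$$[a'_\lambda]-[b'_\lambda]=[a''_\lambda]-[b''_\lambda]\quad\text{in }\operatorname{Gr}(K_c).$$

By the Chinese remainder theorem there is a non-constant polynomial $\pi_i$ such that $\pi_i-\lambda$ has a zero of order exactly $n_{iz}$ at each $z\in Z_{i\lambda}$, and $\pi_i(z)\notin\Lambda$ at the remaining points of $Z_i$. Let $x$ be the morphism of the system on $\mathbf e_{i,m}$. Then $\pi_i(x)-\lambda$ is an invertible morphism times $\prod_{z\in Z_{i\lambda}}(x-z)^{n_{iz}}$. Compose the corresponding isomorphisms $X_z$, using fresh copies of the ports for each factor. This gives an isomorphism with $\pi_i(x)-\lambda$ as its corner. Summing over $i$, we obtain for every $m$ a system with signature
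$$\Big(\bigoplus_{i\in I(c)}\mathbf e_{i,m};\ a''_\lambda;\ b''_\lambda\Big).$$

Choose $w_\lambda$ in $K_c$ with $a''_\lambda\oplus b'_\lambda\oplus w_\lambda\cong a'_\lambda\oplus b''_\lambda\oplus w_\lambda$, and put $z_\lambda=b''_\lambda\oplus w_\lambda$. Adding $b'_\lambda\oplus w_\lambda$ to both ports changes them to $a'_\lambda\oplus z_\lambda$ and $b'_\lambda\oplus z_\lambda$. Applying Lemma 3.4 at each $\lambda$, we reach the signature
$$\Big(Y\oplus\bigoplus_{i\in I(c)}\mathbf e_{i,m};\ a'_\lambda;\ b'_\lambda\Big),$$
where $Y\in K_c$ does not depend on $m$. For large $m$ this state is a summand of $\Phi(c)$, by Lemma 5.3. Lemma 3.2 now lets us add the complement to the state and $V_\lambda$ to the ports. $\square$

**5.5. Lemma.** *For every symbol $(c;a;b)$ of the second kind in $\Pi$, there is a system of the same type in $\mathcal S$ with signature $(\Phi(c);\Phi(a);\Phi(b))$.*

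*Proof.* Let $G_m$, $L_m$ and $W$ be the sums over $U\in\mathcal U(c)$ of $\mathbf g_{U,m}$, $\mathbf l_{U,m}$ and $\mathbf f_U$, respectively. We first note that
$$i\in I(c)\quad\Longrightarrow\quad i\in I(b)\ \text{ or }\ \mathbf e_i\in\langle W\rangle. \tag{$\dagger$}$$
For if $s_i(2c+a)=s_i(c+b)$, then $s_i(b)\ge s_i(c)>0$, and otherwise Lemma 5.2 applies.

Each $\mathbf l_0^\alpha$ occurring in $L_0$ is a port of some $\mathbf e_i$ with $i\in I(c)$. By $(\dagger)$ we can therefore divide the indices $\alpha$ into two classes, so that $L_m=L'_m\oplus L''_m$ with $L'_m\in K_b$ and $L''_m\in\langle W\rangle$.

The blocks $\Xi$ give a system with signature $(G_m;W^{E_m};L_m)$, in which every matrix $1-A(x)$ is invertible. Substituting its isomorphism $X$ into the second state variable of $X$, we get an isomorphism
$$G_m^2\oplus(G_m\oplus W^{2E_m})\longrightarrow G_m\oplus L_m^2$$
with corner $(x_1,x_2x_1)$. This is a system of the required type $A$, because $1-A_1\otimes x_1-A_2\otimes x_2x_1$ is a Schur complement of the invertible matrix
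$$\begin{pmatrix}1-A_1\otimes x_1&-A_2\otimes x_2\\ -1\otimes x_1&1\end{pmatrix}.$$

Let $D$ belong to a collar of depth $1$ for this type. Since $E_m\to\infty$ and $L''_m$ is a summand of $L''_0$, we can fix $m$ such that $W^{E_m}$ contains $(L''_m)^D$. Lemma 3.4, with $z=(L''_m)^2$, then gives a system with signature $(G;V;L)$. Here $G\in K_c$, the object $V\in J_c$ contains $G_m$, and $L=(L'_m)^2\in K_b$.

By Lemma 5.3,
$$\Phi(c)\cong G\oplus Y,\qquad\Phi(b)\cong L\oplus Y',$$
where $Y$ generates $J_c$ and $Y'$ generates $J_b$. By $(\dagger)$, the object $V\oplus Y'$ generates $J_c$, as does $\Phi(a)\oplus Y$. In $\operatorname{Gr}(J_c)$ both have the class $[\Phi(b)]-[G]$, so they are isomorphic.

Consequently $(G;\Phi(a)\oplus Y;\Phi(b))$ is the signature of a system. So is $(Y;\Phi(a);\Phi(a)\oplus Y)$, by Lemma 3.2(i) and (ii). Lemma 3.2(iii) completes the proof. $\square$

Lemmas 5.2, 5.4 and 5.5 supply all the isomorphisms and systems prescribed by $\Pi$. We have proved:

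**5.6. Theorem.** *For every presentation $\Pi$ with a valuation $d$ in $M$, there are a tower $\mathcal S$, a functor $\Phi\colon\mathcal A(\Pi)\to\mathcal S$ and a homomorphism $\chi\colon\mathcal V(\mathcal S)\to M^*$ with $\chi\Phi=d$ on objects. In particular, isomorphic objects of $\mathcal A(\Pi)$ have the same value.* $\square$

## 6. The Realization Theorem

**6.1. Lemma.** *Let $\Pi$ be a presentation with a valuation in $M$, and let $f$ be a morphism of $\mathcal A(\Pi)$. There are a presentation $\Pi'$ with a valuation in $M$ and a value-preserving functor $\mathcal A(\Pi)\to\mathcal A(\Pi')$, under which $f$ acquires an inner inverse, and splits if it is idempotent.*

*Proof.* Take $\mathcal S$, $\Phi$ and $\chi$ from Theorem 5.6. By Proposition 4.8 we may assume that $\mathcal S=\varinjlim\mathcal A(\Pi_m)$. The morphism $\Phi(f)$ has the desired properties in $\mathcal S$. Hence $\Phi$ factors through some $\mathcal A(\Pi_m)$ in which they already hold. Put $\Pi'=\Pi_m$.

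The homomorphism $\chi$ gives a valuation of $\Pi'$ in $M^*$ for which the functor preserves values. Fix integers witnessing that the values of the ports lie in the ideals generated by the values of the states. The conditions on the values of the vertices of $\Pi'$ are then finitely many equations and inequalities with coefficients in $M$. They are solvable in $M^*$, hence in $M$. $\square$

**6.2. Theorem.** *Let $M$ be a countable, conical, almost unperforated refinement monoid and $k$ any countable field. There is a countable regular $k$-algebra $R$ with $\mathcal V(R)\cong M$. If $u$ is an order-unit of $M$, then $R$ can be chosen unital with $(\mathcal V(R),[R])\cong(M,u)$.*

*Proof.* We may replace $k$ by its algebraic closure. Starting from the empty presentation, we construct presentations $\Pi^{(n)}$ with valuations in $M$, and value-preserving functors $\mathcal A(\Pi^{(n)})\to\mathcal A(\Pi^{(n+1)})$. Each step performs one of the following tasks:

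(i) for an element of $M$, add a vertex with that value;

(ii) for two objects with the same value, add an isomorphism symbol;

(iii) for a morphism, apply Lemma 6.1.

The monoid and all these categories are countable. We can therefore arrange that every task arising at any stage is performed, on the images of its data, at some later stage.

The limit category $\mathcal C$ is countable, and it is regular by (iii). The valuations define an additive map from its objects to $M$. By Theorem 5.6, isomorphic objects have the same value, since any isomorphism exists at a finite stage. We obtain a homomorphism $\mathcal V(\mathcal C)\to M$, which is surjective by (i) and injective by (ii).

The algebra $R=\bigoplus_{Y,Y'}\operatorname{Hom}_{\mathcal C}(Y,Y')$ is regular, and $\mathcal V(R)=\mathcal V(\mathcal C)$. If $u$ is an order-unit, choose an object $Y$ of value $u$. Every object is then a summand of a power of $Y$, and we may take $R=\operatorname{End}_{\mathcal C}(Y)$ instead. $\square$

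**6.3. Corollary.** *Every countable tame conical refinement monoid is realized by a regular algebra over any countable field. The same is true of $\mathcal V(A)$, for every separable, unital, $\mathcal Z$-stable $C^*$-algebra $A$ of real rank zero.*

*Proof.* In a tame refinement monoid $nx\le ny$ implies $x\le y$, see [5], so $(*)$ holds. The monoid $\mathcal V(A)$ is countable and conical. It has refinement because $A$ is an exchange ring, [7, Theorem 7.2], and it is almost unperforated by [18]. $\square$

**6.4. Corollary.** *Let $(G,u)$ be a countable interpolation group with order-unit whose positive cone is almost unperforated. Over any countable field there is a unit-regular algebra $R$ with $(K_0(R),[R])\cong(G,u)$ as ordered groups.*

*Proof.* Apply Theorem 6.2 to $G^+$. A unital regular ring with cancellative $\mathcal V(R)$ is unit-regular, [14, Theorem 4.5]. $\square$

**6.5. Corollary.** *For a countable, almost unperforated monoid $M$ with an order-unit, the following conditions are equivalent:*

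(i) *$M\cong\mathcal V(R)$ for a unital regular $QB$-ring $R$;*

(ii) *$M\cong\mathcal V(R)$ for a unital exchange $QB$-ring $R$;*

(iii) *$M$ is a conical refinement monoid, and whenever $a+b_1=a+b_2$ there are $c_1,c_2$ with $\langle c_1\rangle\cap\langle c_2\rangle=0$ and $b_1+c_1=b_2+c_2$.*

*Proof.* By [9, Theorem 8.7], the cancellation condition in (iii) holds in $\mathcal V(R)$ for every unital $QB$-ring, and it characterizes the $QB$-rings among semi-primitive exchange rings. Regular rings are semi-primitive exchange rings, so (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii). Theorem 6.2 gives (iii) $\Rightarrow$ (i). $\square$

**6.6. Remark.** Countability of $M$ cannot be omitted from Theorem 6.2, since the example in [20] is unperforated. Neither can countability of $k$. The wild monoid obtained by successively refining $x_0+y_0=x_0+z_0$ is unperforated, see [5], and Ara and Goodearl proved in [6] that it is not realized by any regular algebra over an uncountable field.

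Almost unperforation enters already in Lemma 2.2(i). Without it, elements that separately fit arbitrarily often under $y$ need not do so together, and the collars of a block may find no room. We do not claim that $(*)$ is necessary for realizability, and the present construction does not treat the monoids in which it fails.
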